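\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\PHP}{\mathrm{PHP}}
\newcommand{\UCP}{\mathrm{UCP}}
\newcommand{\TR}{\mathrm{TR}}
\newcommand{\tin}{\mathrm{in}}
\newcommand{\tout}{\mathrm{out}}
\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\dep}{dp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\val}{val}

\title{Counting axioms, counting gates, pigeonholes}
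\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give two families of tautologies whose bounded-depth Frege proofs have exponential size, even when counting axioms for all moduli are available at once. The first is the injective pigeonhole principle. This proves a conjecture of Ken, and gives a model of bounded arithmetic with an injection from $n+1$ into $n$ but no definable bijection between two different numbers. The second family has polynomial-size bounded-depth proofs with counting gates modulo $p$, for every $p$. This separates counting gates from counting axioms exponentially, a problem left open by the at most quasi-polynomial separation of Impagliazzo and Segerlind. The first proof uses a finite shift resembling one by which Meir made the pigeonhole principle fail in a definably complete structure.
\end{abstract}
\maketitle

\section{Introduction}

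An injection can lose a point and show no local trace of the loss.

\begin{example}\label{ex:shift}
Let $Z$ be a linear order of type $\omega+\omega^*$. Let $f$ fix the initial part and move every point of the final part to its predecessor. Then $f$ is injective and misses $\max Z$.
\end{example}

Induction fails here, because the fixed points of $f$ form a definable cut. Meir \cite{Meir} showed that the cut can be concealed. If the same shift is applied to an aperiodic rotation of a pseudo-finite order, no new one-variable set becomes definable. Thus induction does not imply the pigeonhole principle. For bounded arithmetic this is an earlier theorem of Ajtai \cite{Ajtai}. Both constructions put a set in bijection with itself minus a point, so they destroy counting as well. We ask what can still fail when counting survives, and we work in propositional logic.

\begin{definition}
Formulas are built from variables and $0,1$ by $\neg$ and binary $\lor$. A formula with main connective $\lor$ is a bracketing of $\psi_1\lor\dots\lor\psi_r$ in which no $\psi_i$ has main connective $\lor$; the $\psi_i$ are its \emph{disjuncts}. Its \emph{depth} $\dep$ is $1+\max_i\dep(\psi_i)$. Variables and constants have depth $0$, and negation preserves depth.

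We fix a \emph{Frege system}, that is, a finite, sound and implicationally complete set of schematic rules. The \emph{depth} of a proof is the largest depth of a line, and its \emph{size} is its number of symbols. For a set of clauses $\Gamma$ we write $\neg\Gamma$ for $\bigvee_{\kappa\in\Gamma}\neg\kappa$.
\end{definition}

\begin{definition}
$\PHP^{n+k}_n$ is $\neg\Gamma$, where $\Gamma$ consists of the clauses $\bigvee_j r_{ij}$, $\neg r_{ij}\lor\neg r_{i'j}$ and $\neg r_{ij}\lor\neg r_{ij'}$, for pigeons $i\neq i'$ in $[n+k]$ and holes $j\ne j'$ in $[n]$.
\end{definition}

\begin{fact}[\cite{KPW,PBI}]
For every $d$ there is $\delta>0$ such that, for large $n$, depth-$d$ proofs of $\PHP^{n+1}_n$ have size at least $2^{n^\delta}$.
\end{fact}

The dependence on $d$ was improved in \cite{Hastad}, and superpolynomial bounds with $n/\mathrm{polylog}\,n$ surplus pigeons were proved in \cite{BBPRS}. We now add counting to the proof system.

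\begin{definition}\label{def:count}
Let $\cE$ be a family of nonempty subsets of a finite set $W$ such that the equations $\sum_{E\ni\xi}z_E=1$ $(\xi\in W)$ have no solution in integers. For any formulas $\vphi_E$ $(E\in\cE)$, the formula
\[
\bigvee_{\xi\in W}\neg\bigvee_{E\ni\xi}\vphi_E\ \lor
\bigvee_{E\neq E',\ E\cap E'\neq\emptyset}\neg(\neg\vphi_E\lor\neg\vphi_{E'})
\]
is a \emph{counting axiom}. It says that the selected sets do not partition $W$.
\end{definition}

\begin{example}\label{ex:ucp}
If $q\nmid|W|$ and $\cE$ consists of all $q$-element subsets, we get the usual \emph{counting axioms modulo $q$}.

Ken's \emph{uniform counting principle} $\UCP^{l,q,a}$, where $q\nmid a$, denies that a relation $(x_{ijk})$ between $[l]\times[q]$ and $[a]$ is a bijection from a union of rows $\{i\}\times[q]$ onto $[a]$; see \cite{Ken}. Take $W=([l]\times[q])\sqcup[a]$, and let $\cE$ consist of the rows and the pairs $\{(i,j),k\}$. An integer solution would give $q\mid a$. Select a pair by $x_{ijk}$ and the $i$th row by $\neg\bigvee_kx_{i1k}$. From the resulting counting axiom, $\UCP^{l,q,a}$ follows in constant depth and polynomial size.
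\end{example}

\begin{fact}[\cite{BR}]\label{fact:BR}
For every fixed prime $q$, bounded-depth proofs of $\PHP^{n+1}_n$ with counting axioms modulo $q$ have exponential size.
\end{fact}

The proof of Fact \ref{fact:BR} passes to a bijection between two numbers which differ by a power of $q$. A single instance of $\UCP$ refutes such a bijection, so the method gives nothing once the modulus may vary. Ken made the following conjecture, and proved it for proofs admitting a suitable evaluation by decision trees.

\begin{conjecture}[\cite{Ken}]\label{conj}
There are no bounded-depth polynomial-size proofs of $\PHP^{n+1}_n$ from substitution instances of $\UCP$.
\end{conjecture}

A second way of adding counting is to allow \emph{counting gates modulo $p$} \cite{BIKPRS}. These are connectives saying that the number of true arguments has a given residue. They come with axioms for the empty list and for appending one argument. The gates prove the counting axioms modulo $p$ in polynomial size.

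\begin{fact}[\cite{IS}]\label{fact:IS}
Bounded-depth Frege systems with counting axioms modulo $2$ do not polynomially simulate those with counting gates modulo $2$.
\end{fact}

As Garl\'{\i}k and Ko\l odziejczyk point out, the technique behind Fact \ref{fact:IS} cannot give more than a quasi-polynomial gap. This leaves the following problem; see \cite{IS,GK}.

\begin{question}\label{quest}
On tautologies without counting gates, is there a superquasi-polynomial, or even exponential, separation between counting gates and counting axioms?
\end{question}

A quasi-polynomial simulation would have transferred the known lower bounds for the axioms to the gates.

In this paper we prove Conjecture \ref{conj} and answer Question \ref{quest} positively. We allow all the axioms of Definition \ref{def:count} at once. We show that depth-$d$ proofs of $\PHP^{n+k}_n$ still need size $2^{M^\delta}$, where $M=\min(\sqrt n,n/k)$ and $\delta>0$ depends only on $d$. We also define tautologies $\TR_N$ of size $N^{O(1)}$ which need size $2^{N^\delta}$, although they have polynomial-size bounded-depth proofs with counting gates of any fixed modulus. We know of no earlier superpolynomial lower bound for the system with all moduli.

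Like the construction in \cite{Meir}, our first proof shifts a matching by one step, so that a discrepancy is carried to a place which formulas cannot locate. For the pigeonhole principle we lay out many surplus pigeons along a few long corridors. Each of them can be housed by shifting a segment of one corridor, as in Example \ref{ex:shift}. An integer combination of such shifts behaves as if all were housed. For $\TR_N$, shifts of intervals leave single vertices unmatched, and we move these out of the formula's view. A switching lemma plays the part that quantifier elimination plays in \cite{Meir}.

The other tools are adaptations of known ones. Evaluating formulas by decision trees comes from \cite{Ajtai,KPW,PBI}. The switching lemma is proved by Razborov's encoding method, which is carried out for matchings in \cite{UF}. The use of signed weights, or designs, against counting axioms follows \cite{BIKPP,BIKPRS,BR}. The two underlying designs are essentially those of \cite{BCEIP} and of \cite{BCIP,RMNR}.

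We obtain no lower bound for systems with counting gates, and none for $2n$ pigeons and $n$ holes. We also do not address the conjectures of \cite{Ken} on the oddtown theorem and Fisher's inequality.

\subsection*{Outline}
Section \ref{sec:prelim} introduces boards and trees. In Section \ref{sec:def} we define $\TR_N$ and place the two tautologies on boards $\cB_1$ and $\cB_2$. In Section \ref{sec:elim} we show that, once most of a board is filled, every formula of a short proof is decided by a few queries. In Section \ref{sec:shift} we use shifts to assign integer weights to the answers. In Section \ref{sec:proofs} we check that these weights rule out a failure of any counting axiom, and deduce the results.

\section{Preliminaries - boards and trees}\label{sec:prelim}

Fix $d\geq2$. Let $t$ be a multiple of $5$, sufficiently large in terms of $d$ and the Frege system, and assume
\begin{equation}\label{eq:param}
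L=10t^2,\qquad N\geq L^{32^d}.
\end{equation}

\begin{definition}
A \emph{template} consists of finitely many \emph{classes} and \emph{types}, an incidence relation between them, and a \emph{charge} $c(V)\in\{0,1\}$ for every class $V$. Every class is incident to between $1$ and $5$ types, and every type to between $1$ and $5$ classes.

In the \emph{board} $\cB(N)$, a class $V$ incident to $r$ types becomes a set of $rN+c(V)$ vertices. An \emph{atom} of type $e$ consists of one vertex from each class incident to $e$, and carries the label $e$. A \emph{position} is a set of pairwise disjoint atoms. Two positions are \emph{compatible} if their union is a position. An atom is \emph{available} at $\pi$ if it is disjoint from all atoms of $\pi$.

Let $n_e(\pi)$ be the number of atoms of type $e$ in $\pi$. The \emph{slack} of $\pi$ is $\slk(\pi)=N-\max_en_e(\pi)$. We call $\pi$ \emph{$\ell$-regular} if $n_e(\pi)=N-\ell$ for all $e$.
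\end{definition}

\begin{remark}\label{rem:room}
A position $\pi$ leaves $c(V)+\sum_e(N-n_e(\pi))$ vertices of $V$ uncovered, where $e$ ranges over the types incident to $V$. Hence:
\begin{enumerate}
\item If $\slk(\pi)\ge1$, every class has at least $\slk(\pi)$ uncovered vertices, and every uncovered vertex lies in an available atom.
\item If $n_e(\pi)\le k_e\le N$ for all $e$, then $\pi$ extends to a position with $k_e$ atoms of each type $e$.
\item The vertices left uncovered by an $\ell$-regular position form a copy of $\cB(\ell)$, its \emph{residual board}.
\end{enumerate}
\end{remark}

\begin{definition}
A \emph{tree over} a position $\rho$ has positions as nodes and $\emptyset$ as root. An inner node $\tau$ \emph{queries} a vertex $w$ not covered by $\rho\cup\tau$. Its children are the $\tau\cup\{a\}$, where $a\ni w$ is available at $\rho\cup\tau$. The leaves are called \emph{branches}. We only use trees of height at most $\slk(\rho)$, so every query has an answer.
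\end{definition}

\begin{lemma}\label{lem:follow}
Let $T$ be a tree of height at most $s$ over $\rho$, and let $\pi\supseteq\rho$ with $\slk(\pi)\ge s$. There is a tree $T'$ of height at most $s$ over $\pi$ such that, for every branch $\sigma'$ of $T'$, the position $\pi\cup\sigma'$ contains a branch of $T$.
\end{lemma}
\begin{proof}
Walk down $T$. If the queried vertex is covered by an atom of $\pi$, follow that atom. Otherwise let $T'$ query it, and follow the answer.
\end{proof}

\begin{definition}
A \emph{weight} over a regular position $\rho$ is an integer-valued function $\omega$ on the positions of the residual board with at most $4t$ atoms, such that $\omega(\emptyset)=1$. A query of $w$ at $\tau$ is \emph{sound} for $\omega$ if
\begin{equation}\label{eq:sound}
\omega(\sigma)=\sum_{a\ni w\text{ available at }\rho\cup\sigma}\omega(\sigma\cup\{a\})
\end{equation}
for every $\sigma\supseteq\tau$ with $|\sigma|<4t$ which does not cover $w$. A tree over $\rho$ is \emph{sound} if all its queries are.
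\end{definition}

\begin{lemma}\label{lem:sum}
Let $T$ be a sound tree of height at most $2t$, and let $|\sigma|\le2t$. Then $\omega(\sigma)=\sum_\tau\omega(\sigma\cup\tau)$, where $\tau$ ranges over the branches of $T$ compatible with $\sigma$.
\end{lemma}
\begin{proof}
Let $\tau$ be an inner node compatible with $\sigma$, querying $w$. It suffices to show that $\omega(\sigma\cup\tau)$ is the sum of $\omega(\sigma\cup\tau')$ over the children $\tau'$ compatible with $\sigma$. If $\sigma$ covers $w$, there is exactly one such child, and $\sigma\cup\tau'=\sigma\cup\tau$. Otherwise apply \eqref{eq:sound} to $\sigma\cup\tau$.
\end{proof}

\section{Definitions of $\cB_1$ and $\cB_2$}\label{sec:def}

\begin{definition}\label{def:int}
An \emph{interpretation} of a set of clauses $\Gamma$ on a board specifies the positions at which each variable is \emph{true} and those at which it is \emph{false}, so that:
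\begin{enumerate}
\item These two families are disjoint and closed under extension.
\item Each variable is true or false at every branch of some tree of height at most $2$ over $\emptyset$.
\item For each clause of $\Gamma$ there is a set of at most two vertices such that every position covering it makes some literal of the clause true.
\end{enumerate}
Variables not occurring in $\Gamma$ are always false.
\end{definition}

\begin{definition}\label{def:B1}
Suppose $m=N+k$ and $n\ge 2Nm+N$. The template of $\cB_1$ has classes $V_0,\dots,V_{2m}$, and the odd ones have charge $1$ while the even ones have charge $0$. One type is incident to $V_0$ alone. For each $1\le j\le2m$, one type is incident to $V_{j-1}$ and $V_j$.

The odd classes of $\cB_1(N)$ have $2Nm+m$ vertices, which we identify with pigeons. The even classes have $2Nm+N$ vertices, which we identify with holes. Equally many pigeons and holes remain, and we pair them off.

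If $\{i,j\}$ is an atom, $r_{ij}$ is true at $\pi$ when $\pi$ contains this atom, and false when another atom of $\pi$ meets it. For the pairs outside the board, $r_{ij}$ is always true. All other $r_{ij}$ are always false.
\end{definition}

This interprets the clauses of $\PHP^{n+k}_n$. For Definition \ref{def:int}(3), cover the pigeon or hole common to all variables of the clause, if it lies on the board. The singleton atoms in $V_0$ stand for empty holes.

The second tautology says that a cardinality cannot change while it is handed along pointers in an acyclic graph.

\begin{definition}
Let $\Pi$ be the pyramid with $N$ rows. Its nodes are the pairs $(i,j)$ with $i,j\ge0$ and $i+j<N$, and its apex is $o=(0,0)$. A node $u=(i,j)$ outside the bottom row has children $u'=(i+1,j)$ and $u''=(i,j+1)$.

For each $u\in\Pi$ take variables $y_{u,1},\dots,y_{u,2N}$ and a \emph{counter} with nodes $(u,i,b)$, where $0\le i\le2N$ and $b\in\bZ/3\bZ$. For $i<2N$ and $\beta\in\{0,1\}$ there is an arc from $(u,i,b)$ to $(u,i+1,b+\beta)$. It is \emph{on} if $y_{u,i+1}=\beta$, and \emph{off} if $y_{u,i+1}=1-\beta$. Identify $(u,0,0)$ with $u$. If $u$ has children, identify $(u,2N,1)$ with $u'$ and $(u,2N,2)$ with $u''$.

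The resulting graph $G$ is acyclic and has in-degree at most $4$. Under any assignment, exactly one arc out of each non-sink is on.
\end{definition}

\begin{definition}
Take variables for a set $X_v\subseteq[2N]$ for each node $v$ of $G$, and for relations $R_\alpha$ and $R_v$. The tautology $\TR_N$ is $\neg\Gamma$, where $\Gamma$ says:
\begin{enumerate}
\item If the arc $\alpha$ from $v$ to $v'$ is on, then $R_\alpha$ is a bijection from $X_v\sqcup([2N]\setminus X_{v'})\sqcup[N]$ onto $[3N]$.
\item If $v$ is a sink, then $R_v$ is a bijection from $X_v$ onto $[N]$.
\item $R_o$ is a bijection from $X_o$ onto $[N+1]$.
\end{enumerate}
To write these as clauses, let $\lambda_i$ be the literal or constant saying that $i$ lies in the intended domain of $R$. We use
\begin{gather*}
\neg\lambda_i\lor\textstyle\bigvee_jR(i,j),\qquad \lambda_i\lor\neg R(i,j),\qquad \bigvee_iR(i,j),\\
\neg R(i,j)\lor\neg R(i',j),\qquad\neg R(i,j)\lor\neg R(i,j')
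\end{gather*}
for $i\ne i'$ and $j\ne j'$. In (1) we add the literal ``$\alpha$ is off'' to each clause.
\end{definition}

\begin{proposition}\label{prop:upper}
For every $p\ge2$, the formulas $\TR_N$ have constant-depth proofs of size $N^{O(1)}$ with counting gates modulo $p$.
\end{proposition}
\begin{proof}
By induction on the length of a list, the axioms for the gates give constant-depth polynomial-size proofs of three facts. Residues add under concatenation. An adjacent transposition, and hence any permutation, preserves the residue. A list with no true entry has residue $0$, and a list with exactly one has residue $1$. Listing the entries of a bijection first by rows and then by columns, we derive that its domain and its range have the same residue.

We now derive $|X_v|\equiv N$ for all $v$, starting from the sinks. If it is known for both successors of $v$, then whichever arc is on gives $|X_v|+N+N\equiv3N$. At $o$ this contradicts $|X_o|\equiv N+1$.
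\end{proof}

\begin{definition}
The board $\cB_2(N)$ has the following classes and types.
\begin{itemize}
\item For $u\in\Pi$, a class $Y_u$ of size $2N$, incident to two types $0_u$ and $1_u$.
\item For $v\in G$, a class $A_v$ of size $2N$, incident to two types $\tin_v$ and $\tout_v$.
\item For an arc $\alpha$ from $v$ to $v'$, a class $C_\alpha$ of size $3N$, incident to $\tin_v$, $\tout_{v'}$ and a type $f_\alpha$; and a class $D_\alpha$ of size $N$, incident to $f_\alpha$ only.
\item For $v$ a sink or $v=o$, a class $B_v$ incident to $\tin_v$ only.
\end{itemize}
The charge of $B_o$ is $1$, and all other charges are $0$. The template stays fixed when we pass to a residual board.

The variable $y_{u,i}$ is true or false when the $i$th vertex of $Y_u$ is covered by an atom of type $1_u$ or $0_u$, respectively. We call this vertex the \emph{switch} of the arcs controlled by $y_{u,i}$. In the same way, ``$i\in X_v$'' is true or false when the $i$th vertex of $A_v$ is covered by an atom of type $\tin_v$ or $\tout_v$.

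Regard $R_v$ as a relation between $A_v$ and $B_v$. Then $R_v(i,j)$ is true at $\pi$ if an atom of $\pi$ contains both $i$ and $j$, and false if an atom of $\pi$ contains just one of them. Regard $R_\alpha$ as a relation between $A_v\sqcup A_{v'}\sqcup D_\alpha$ and $C_\alpha$. If $\alpha$ is on at $\pi$, the same rule applies. If $\alpha$ is off at $\pi$, all $R_\alpha(i,j)$ are false. If the switch is uncovered, they have no value.
\end{definition}

This is an interpretation. Each variable is decided, and each clause is made true, by covering the relevant switch, if there is one, and one of the vertices $i,j$.

\section{Elimination of disjunctions}\label{sec:elim}

A position \emph{settles} a family $F$ of positions if it contains a member of $F$ or is incompatible with all members of $F$. This property passes to extensions.

\begin{lemma}\label{lem:switch}
Suppose $\ell\ge t$, $N'\ge\ell^{32}$, and the template has at most $2^t$ types. Let fewer than $2^{t-1}$ families of positions of $\cB(N')$ be given, all members having at most $t$ atoms. Then there is an $\ell$-regular $\rho$ such that each family has a tree of height at most $t$ over $\rho$, with $\rho\cup\sigma$ settling the family for every branch $\sigma$.
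\end{lemma}
\begin{proof}
Put $A=N'-2\ell$, $Q=(11\ell)^5$ and $s=t/5$. Let $\Omega$ be the set of positions with $n_e\ge A$ for all $e$. Such a position leaves at most $11\ell$ vertices of each class uncovered. So at most $Q$ available atoms have a given type, and at most $Q$ contain a given vertex.

Let $\nu(\rho)$ be the number of positions with the same vector $(n_e)_e$ as $\rho$. Give $\rho\in\Omega$ the mass
\[
\mu(\rho)=\nu(\rho)^{-1}\prod_e2^{A-n_e(\rho)-1}.
\]
Then $\mu(\Omega)\le1$. By Remark \ref{rem:room}(2), the set $\Omega_0=\{\rho\in\Omega:\slk(\rho)\ge\ell\}$ has mass at least $1-2^t2^{-\ell-1}\ge1/2$. If $a$ is available at $\rho\in\Omega$, double counting gives $A\,\nu(\rho\cup\{a\})\le Q\,\nu(\rho)$, so
\begin{equation}\label{eq:mass}
\mu(\rho)\le\frac{2Q}{A}\,\mu(\rho\cup\{a\}).
\end{equation}

Fix one of the families, $F$, and order it. For $\rho\in\Omega_0$ make queries in stages, starting from $\pi_0=\rho$. Stop if $\pi_{i-1}$ settles $F$. Otherwise let $\tau_i$ be the first member of $F$ compatible with $\pi_{i-1}$, and let $\eta_i=\tau_i\setminus\pi_{i-1}$, which is nonempty. Query the vertices of $\eta_i$ in a fixed order, skipping those already covered. Let $\sigma_i$ be the set of answers, and put $\pi_i=\pi_{i-1}\cup\sigma_i$. Call $\rho$ \emph{bad} if some sequence of answers leads to a $(t+1)$st query.

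Let $\rho$ be bad, and fix such a sequence. Stage $i$ makes at most $5|\eta_i|$ queries, so there is a least $r$ with $|\eta_1|+\dots+|\eta_r|\ge s$. Shrink $\eta_r$ to make the sum exactly $s$. The atoms of $\eta_j$ are available at $\pi_{j-1}$, which covers all vertices of the earlier $\eta_i$. Hence
\[
\rho_i=\pi_{i-1}\cup\eta_i\cup\dots\cup\eta_r\qquad(1\le i\le r)
\]
are positions. Moreover, $\tau_i$ is the first member of $F$ compatible with $\rho_i$. Indeed, the earlier members are incompatible with $\pi_{i-1}$, while $\tau_i\subseteq\rho_i$ for $i<r$, and $\rho_r\subseteq\pi_{r-1}\cup\tau_r$.

For each of the $s$ atoms in $\bigcup_i\eta_i$, record its index in $\tau_i$ and whether it is the last atom of $\eta_i$. If $i<r$, record also which atom of $\sigma_i$ covers each of its vertices. Every vertex of $\sigma_i$ either belongs to an atom of $\eta_i$ or is not covered by $\rho_1$, and no vertex of either kind is covered by $\rho$. So, given $\rho_1$ and $\eta_i$, each covering atom is specified by a number at most $Q$. There are thus at most $(2tQ^5)^s$ records.

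From $\rho_1$ and the record we recover successively $\tau_i$, $\eta_i$, $\sigma_i$ and $\rho_{i+1}=(\rho_i\setminus\eta_i)\cup\sigma_i$. Finally we recover $\rho=\rho_1\setminus\bigcup_i\eta_i$. Since $\rho_1\in\Omega$, inequality \eqref{eq:mass} bounds the mass of the bad positions by
\[
\left(\frac{4tQ^6}{A}\right)^s\le\left(\frac{8\cdot11^{30}}{\ell}\right)^{t/5}\le2^{-t}.
\]
So some $\rho\in\Omega_0$ is bad for none of the families. Extend it to an $\ell$-regular position and apply Lemma \ref{lem:follow}.
\end{proof}

For the rest of the section, fix an interpretation on a board $\cB(N)$.

\begin{definition}
We define truth and falsity of formulas at a position $\pi$. The constants have their usual values, and negation exchanges true and false. A disjunction $\vphi$ is \emph{true} at $\pi$ if one of its disjuncts is. It is \emph{false} at $\pi$ if no disjunct is true at any $\pi'\supseteq\pi$ with $\slk(\pi')\ge t\dep(\vphi)$.

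A tree over $\rho$ \emph{decides} $\vphi$ if $\vphi$ is true or false at $\rho\cup\sigma$ for every branch $\sigma$. If such a tree of height at most $s$ exists, $\vphi$ is \emph{$s$-shallow} over $\rho$.
\end{definition}

\begin{remark}\label{rem:truth}
The following are immediate from the definition, by induction where needed.
\begin{enumerate}
\item Truth and falsity pass to extensions. By Lemma \ref{lem:follow}, being $s$-shallow passes to extensions of slack at least $s$.
\item If $\slk(\pi)\ge t\dep(\vphi)$, then $\vphi$ is not both true and false at $\pi$.
\item For arbitrary formulas, $\vphi\lor\psi$ is true at $\pi$ if and only if $\vphi$ or $\psi$ is.
\end{enumerate}
\end{remark}

\begin{lemma}\label{lem:local}
Let $\vphi$ be $t$-shallow over $\rho$, and true at some $\pi\supseteq\rho$ with $\slk(\pi)\ge t(\dep(\vphi)+1)$. Then $\vphi$ is true at $\rho\cup\sigma$ for some $\sigma$ compatible with $\pi$, with $|\sigma|\le t$. The same holds with ``false'' in place of ``true''.
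\end{lemma}
\begin{proof}
By Lemma \ref{lem:follow}, we can add at most $t$ atoms to $\pi$ so that it contains a branch $\sigma$ of a tree deciding $\vphi$. By Remark \ref{rem:truth}, the values at $\pi$ and at $\rho\cup\sigma$ agree.
\end{proof}

\begin{proposition}\label{prop:elim}
Suppose the template has at most $2^t$ types. Let $\Phi$ be a set of fewer than $2^{t-1}$ formulas of depth at most $d$, closed under subformulas. Then there is an $L$-regular position over which all members of $\Phi$ are $t$-shallow.
\end{proposition}
\begin{proof}
Put $L_i=L^{32^{d-i}}$. We find $L_i$-regular positions $\rho_0\subseteq\dots\subseteq\rho_d$ such that the members of $\Phi$ of depth at most $i$ are $t$-shallow over $\rho_i$. By Definition \ref{def:int}(2), any $L_0$-regular $\rho_0$ will do.

Given $\rho_{i-1}$, consider a disjunction $\vphi\in\Phi$ of depth $i$. Let $F_\vphi$ consist of the positions $\tau$ of the residual board, with at most $t$ atoms, such that some disjunct of $\vphi$ is true at $\rho_{i-1}\cup\tau$. If $\pi\supseteq\rho_{i-1}$ contains a member of $F_\vphi$, then $\vphi$ is true at $\pi$. If $\pi$ is incompatible with all members of $F_\vphi$, then $\vphi$ is false at $\pi$, by Lemma \ref{lem:local} applied to the disjuncts. So we obtain $\rho_i$ by applying Lemma \ref{lem:switch} to the families $F_\vphi$ in the residual board, with $\ell=L_i$.
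\end{proof}

\section{Shifts in $\cB_1$ and $\cB_2$}\label{sec:shift}

In this section $\ell=L-t$, and $\rho$ is an arbitrary $\ell$-regular position. We write $[\,\cdot\,]$ for the indicator of a statement. Both weights will have the form
\[
\omega(\sigma)=\Lambda\bigl([\sigma\subseteq M_x]\bigr),
\]
where $(M_x)_x$ is a family of positions of the residual board, and $\Lambda$ is an additive integer-valued functional on functions of $x$, with $\Lambda(1)=1$. For such a weight, the two sides of \eqref{eq:sound} differ by
\begin{equation}\label{eq:defect}
\Lambda\bigl([\sigma\subseteq M_x]\cdot[M_x\text{ does not cover }w]\bigr).
\end{equation}

We begin with $\cB_1$. Let $g$ range over the partial injections from $[m]$ to $[\ell]$. A function of $g$ has \emph{degree at most $s$} if it is an integer combination of the functions $[\gamma\subseteq g]$, where $\gamma$ is a partial injection with $|\gamma|\le s$. Degrees are subadditive under products. The next lemma is a form of the design in \cite{BCEIP}.

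\begin{lemma}\label{lem:inj}
There is an additive functional $\Lambda$ from the functions of degree at most $4t$ to $\bZ$, with $\Lambda(1)=1$, such that $\Lambda(F\cdot[j\notin\dom g])=0$ whenever $j\in[m]$ and $F$ has degree less than $4t$.
\end{lemma}
\begin{proof}
Put $T_s=s(s+1)/2$, so that $T_{4t}\le\ell$. For $I\subseteq[m]$ with $|I|=s\le4t$ we define a formal integer combination $\theta_I$ of injections $I\to[T_s]$, whose restriction to $I\setminus\{i\}$ is $\theta_{I\setminus\{i\}}$ for every $i\in I$.

Let $\theta_\emptyset$ be the empty map. For $s>0$ choose a bijection $h:I\to[T_s]\setminus[T_{s-1}]$. For $J\subsetneq I$, obtain $\theta_J^h$ by extending every map in $\theta_J$ by $h|_{I\setminus J}$. Set
\[
\theta_I=\sum_{J\subsetneq I}(-1)^{s-|J|-1}\theta_J^h.
\]
On restriction to $I\setminus\{i\}$, the terms for $J$ and $J\cup\{i\}$ cancel whenever $J\subsetneq I\setminus\{i\}$. Only $\theta_{I\setminus\{i\}}$ remains, as required.

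The functions $[\gamma\subseteq g]$ are linearly independent. Define $\Lambda([\gamma\subseteq g])$ to be the coefficient of $\gamma$ in $\theta_{\dom\gamma}$. It suffices to check the conclusion for $F=[\gamma\subseteq g]$. It is trivial if $j\in\dom\gamma$, and otherwise it is the restriction property.
\end{proof}

\begin{proposition}\label{prop:B1}
In $\cB_1$ there is a weight over $\rho$ for which all queries are sound.
\end{proposition}
\begin{proof}
Name the vertices of the residual board as follows, with $x\in[\ell]$. Those of $V_{2i-1}$ are $a_{i,x}$, $b_{i,x}$ and one surplus pigeon $s_i$. Those of $V_{2i}$ are $c_{i,x}$ and, if $i<m$, also $d_{i,x}$. The \emph{corridor} $x$ is the path
\[
c_{0,x},\ a_{1,x},\ c_{1,x},\ \dots,\ a_{m,x},\ c_{m,x}.
\]
For a partial injection $g$, let $M_g$ consist of all the atoms $\{b_{i,x},d_{i-1,x}\}$ together with the following.
\begin{itemize}
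\item If $x$ is not a value of $g$: the singleton $\{c_{0,x}\}$ and all $\{a_{i,x},c_{i,x}\}$.
\item If $g(j)=x$: the atoms $\{a_{i,x},c_{i-1,x}\}$ for $i<j$, the atom $\{s_j,c_{j-1,x}\}$, and the atoms $\{a_{i,x},c_{i,x}\}$ for $i\ge j$.
\end{itemize}
Thus $s_j$ enters the corridor $g(j)$, and the pigeons before it in that corridor move one step towards the empty hole.

The position $M_g$ covers everything except the $s_j$ with $j\notin\dom g$. For each atom $a$, the function $[a\in M_g]$ has degree at most $1$. For example, for $a=\{a_{i,x},c_{i-1,x}\}$ it equals $\sum_{j>i}[g(j)=x]$. Hence $[\sigma\subseteq M_g]$ has degree at most $|\sigma|$. With $\Lambda$ as in Lemma \ref{lem:inj}, the weight is defined and \eqref{eq:defect} always vanishes.
\end{proof}

We turn to $\cB_2$. A \emph{move} on $\Pi$ places or removes a pebble at a node all of whose children carry pebbles. In particular, moves in the bottom row are always allowed.

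\begin{fact}[\cite{Cook}]\label{fact:Cook}
Any sequence of moves which starts with no pebbles and pebbles the apex of $\Pi$ uses at least $N$ pebbles at some moment.
\end{fact}

Let $x$ range over $\{0,1\}^\Pi$. For $u$ in the bottom row, read $x_{u'}$ and $x_{u''}$ as $0$. Put $\Delta_u=x_u(1-x_{u'})(1-x_{u''})$. The next lemma is the pebbling design; see \cite{BCIP,RMNR}.

\begin{lemma}\label{lem:pebble}
There is an additive functional $\Lambda$ from the integer-valued functions of $x$ to $\bZ$, with $\Lambda(1)=1$, such that
\[
\Lambda(F\cdot(1-x_o))=\Lambda(F\cdot\Delta_u)=0
\]
whenever $u\in\Pi$ and $F$ depends on at most $N-4$ coordinates.
\end{lemma}
\begin{proof}
The functions $z_U=\prod_{u\in U}(1-x_u)$, for $U\subseteq\Pi$, form a basis over $\bZ$. Put $\Lambda(z_U)=1$ if the configuration $U$ can be reached from $\emptyset$ with fewer than $N$ pebbles at all times, and $\Lambda(z_U)=0$ otherwise.

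We may assume $F=z_U$ with $|U|\le N-4$. Then $\Lambda(z_{U\cup\{o\}})=0$ by Fact \ref{fact:Cook}. Also $F\Delta_u=z_{U'}-z_{U'\cup\{u\}}$, where $U'$ consists of $U$ and the children of $u$. These two configurations have fewer than $N$ pebbles and differ by at most one reversible move. So both are reachable or neither is.
\end{proof}

Order each class of the residual board of $\rho$. Call the last vertices of $C_\alpha$ and of $D_\alpha$ the \emph{ends} of the arc $\alpha$.

\begin{lemma}\label{lem:B2weight}
In $\cB_2$ there is a weight over $\rho$ such that a query of $w$ at $\tau$ is sound, except possibly when $w$ is an end of an arc which is not on at $\rho\cup\tau$.
\end{lemma}
\begin{proof}
We shall choose numbers $\varepsilon_e=\varepsilon_e(x)\in\{-1,0,1\}$ such that, for each class $V$, the sum $\varepsilon(V)$ over the incident types is at most $c(V)$. Given these, cut each class of the residual board into consecutive intervals, starting from its first vertex. There is one interval of length $\ell+\varepsilon_e$ for each incident type $e$, in a fixed order of the types. The $i$th atom of type $e$ in $M_x$ consists of the $i$th points of the intervals belonging to $e$. A change in $\varepsilon_e$ shifts the later intervals, and $M_x$ covers all but the last $c(V)-\varepsilon(V)$ vertices of $V$.

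Let $b_u=0$ if $x_u=0$, let $b_u=1$ if $x_u=x_{u'}=1$, and let $b_u=2$ otherwise. Choose $\varepsilon_{1_u}\equiv b_u-N\pmod3$ and $\varepsilon_{0_u}=-\varepsilon_{1_u}$. Then $\rho\cup M_x$ gives a value to every $y_{u,i}$, and $N+\varepsilon_{1_u}$ of them are true. So the arcs that are on lead from $u$ to $(u,2N,b_u)$.

Define $\val(u)=x_u$ for $u\in\Pi$, and $\val(v)=0$ for sinks $v$. From any other node $v$, follow the arcs that are on to the last level of its counter, and let $\val(v)$ be the value of the node reached. For an arc $\alpha$ from $v$ to $v'$ put $\partial_\alpha=\val(v)-\val(v')$. By the choice of $b_u$, if $\alpha$ is on then
\begin{equation}\label{eq:arc}
\partial_\alpha=\Delta_u\ \text{ if $v=u\in\Pi$},\qquad \partial_\alpha=0\ \text{ if $v\notin\Pi$}.
\end{equation}
Set
\[
\varepsilon_{\tin_v}=\val(v),\qquad\varepsilon_{\tout_v}=-\val(v),\qquad\varepsilon_{f_\alpha}=-\max(\partial_\alpha,0).
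\]
Then $\varepsilon(C_\alpha)=\min(\partial_\alpha,0)$, $\varepsilon(D_\alpha)=-\max(\partial_\alpha,0)$ and $\varepsilon(B_o)=x_o$. All other classes have $\varepsilon(V)=0$. So $M_x$ is defined.

Each $\varepsilon_e$ depends on at most three coordinates $x_u,x_{u'},x_{u''}$. Whether a given atom belongs to $M_x$ depends on at most $25$ of the $\varepsilon_e$. For $|\sigma|\le4t$, the function $F=[\sigma\subseteq M_x]$ therefore depends on at most $300t\le N-4$ coordinates. Take $\Lambda$ from Lemma \ref{lem:pebble}.

Only ends of arcs and the last vertex of $B_o$ can be uncovered. For the latter, \eqref{eq:defect} equals $\Lambda(F\cdot(1-x_o))=0$. Suppose $w$ is an end of an arc $\alpha$ which is on at $\rho\cup\tau$, and $\sigma\supseteq\tau$. Then \eqref{eq:arc} holds wherever $F\neq0$. So the function inside \eqref{eq:defect} is $F\Delta_u$ if $w\in D_\alpha$ and $\alpha$ leaves $u\in\Pi$, and is $0$ otherwise. In both cases \eqref{eq:defect} vanishes.
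\end{proof}

The shifts do leave vertices uncovered at arcs that are off. We show that a formula never needs to look at them.

\begin{lemma}\label{lem:inv}
Let $h$ be a transposition of two vertices of $C_\alpha$, or of two vertices of $D_\alpha$. If $\alpha$ is off at $\pi$, then the same formulas are true, and the same formulas are false, at $\pi$ and at $h\pi$.
\end{lemma}
\begin{proof}
Argue by induction on the formula, for all such $\pi$ at once. The variables of $R_\alpha$ are false at both positions, and $h$ does not affect the other variables. For the falsity of a disjunction, note that $h$ maps the extensions of $\pi$ bijectively to those of $h\pi$ and preserves slack. The other cases are immediate.
\end{proof}

\begin{proposition}\label{prop:B2}
In $\cB_2$ there is a weight over $\rho$ such that every formula which is $t$-shallow over $\rho$ is decided by a sound tree of height at most $2t$.
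\end{proposition}
\begin{proof}
Take the weight of Lemma \ref{lem:B2weight}. It suffices to prove the following by induction on $s$. If $\pi\supseteq\rho$ has slack at least $2s+2$ and $\vphi$ is $s$-shallow over $\pi$, then $\vphi$ is decided by a tree of height at most $2s$ over $\pi$ which queries ends of arcs only where those arcs are on.

We may assume that the given tree has a root query $w$. If $w$ is not an end, keep it and apply the induction hypothesis to the subtrees.

Suppose $w$ is an end of $\alpha$. First query the switch of $\alpha$, unless $\pi$ covers it, and let $\pi'$ be a resulting position. Then $\vphi$ is $(s-1)$-shallow over $\pi'\cup\{a\}$ for every $a\ni w$ available at $\pi'$. If $\alpha$ is on at $\pi'$, query $w$ and apply the induction hypothesis.

If $\alpha$ is off at $\pi'$, choose another uncovered vertex $w'$ in the class of $w$. It is not an end. The transposition of $w$ and $w'$ fixes $\pi'$. By Lemma \ref{lem:inv}, $\vphi$ is therefore $(s-1)$-shallow over $\pi'\cup\{a\}$ for every available $a\ni w'$. Query $w'$ instead of $w$, and apply the induction hypothesis.
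\end{proof}

\section{Proofs with counting axioms}\label{sec:proofs}

Let $\neg\Gamma$ be either $\PHP^{n+k}_n$, interpreted on $\cB_1(N)$, or $\TR_N$, interpreted on $\cB_2(N)$. Suppose it has a proof with counting axioms, of depth at most $d$ and size less than $2^{t-1}$. In both cases the template has no more types than $\Gamma$ has variables. So Proposition \ref{prop:elim} gives an $L$-regular $\rho$ over which all subformulas of the proof are $t$-shallow.

Call a formula \emph{rejected} if it is false at $\rho\cup\sigma$ for some $\sigma$ with $|\sigma|\le t$.

\begin{lemma}\label{lem:rules}
The last line $\neg\Gamma$ is rejected. If the conclusion of an application of a Frege rule in the proof is rejected, then so is one of its premises.
\end{lemma}
\begin{proof}
Suppose a clause $\kappa\in\Gamma$ is false at a position of slack at least $t\dep(\neg\Gamma)$. By Definition \ref{def:int}(3), adding at most two atoms makes $\kappa$ true as well, contradicting Remark \ref{rem:truth}(2). So $\neg\Gamma$ is false at $\rho$.

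Now let the conclusion of a rule be false at $\rho\cup\sigma$, with $|\sigma|\le t$. Let $c$ bound the number of subformulas in a schematic rule. By Lemma \ref{lem:follow}, adding at most $ct$ atoms gives a position $\pi$ at which the instances of all these subformulas have a value. We have $\slk(\pi)\ge L-(c+1)t\ge(d+1)t$. By Remark \ref{rem:truth}, the values are unique and obey the truth tables. As the rule is sound, some premise is false at $\pi$. By Lemma \ref{lem:local}, that premise is rejected.
\end{proof}

\begin{lemma}\label{lem:axioms}
No counting axiom of the proof is rejected.
\end{lemma}
\begin{proof}
Suppose that an axiom as in Definition \ref{def:count} is rejected. Then it is false at some $(L-t)$-regular $\rho'\supseteq\rho$. We work over $\rho'$, and write ``at $\sigma$'' for ``at $\rho'\cup\sigma$''. All positions below have at most $5t$ further atoms. Their slack is thus at least $dt$, and no disjunct of the axiom is true at any of them.

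By Proposition \ref{prop:B1} or \ref{prop:B2}, there are a weight $\omega$ and sound trees of height at most $2t$ as follows: $T_E$ decides $\vphi_E$, and $T_\xi$ decides $\bigvee_{E\ni\xi}\vphi_E$. Put
\[
z_E=\sum\{\omega(\sigma):\sigma\text{ is a branch of }T_E\text{ at which }\vphi_E\text{ is true}\}.
\]
We claim that $\sum_{E\ni\xi}z_E=1$ for every $\xi\in W$. This contradicts the assumption on $\cE$.

Fix $\xi$. If $E\neq E'$ both contain $\xi$, then $\vphi_E$ and $\vphi_{E'}$ are not both true at any $\sigma$ with $|\sigma|\le4t$. Otherwise, add at most $t$ atoms to give $\neg\vphi_E\lor\neg\vphi_{E'}$ a value. It cannot be true, so it is false, and a disjunct of the axiom is true.

Similarly, $\bigvee_{E\ni\xi}\vphi_E$ is not false at a branch $\tau$ of $T_\xi$. So there is exactly one $E(\tau)\ni\xi$ with $\vphi_{E(\tau)}$ true at $\tau$.

Let $E\ni\xi$, and let $\sigma$ be a branch of $T_E$ compatible with $\tau$. Evaluating at $\sigma\cup\tau$, we see that $\vphi_E$ is true at $\sigma$ if and only if $E=E(\tau)$. Applying Lemma \ref{lem:sum} first to $T_\xi$ and then to $T_E$, we get
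\[
z_E=\sum_{\tau:\,E(\tau)=E}\ \ \sum_{\sigma\text{ compatible with }\tau}\omega(\sigma\cup\tau)=\sum_{\tau:\,E(\tau)=E}\omega(\tau),
\]
where $\sigma$ and $\tau$ range over the branches of $T_E$ and $T_\xi$. Summing over $E\ni\xi$ and using Lemma \ref{lem:sum} once more gives $\sum_\tau\omega(\tau)=\omega(\emptyset)=1$.
\end{proof}

\begin{corollary}\label{cor:main}
Under \eqref{eq:param}, every proof of $\neg\Gamma$ with counting axioms and of depth at most $d$ has size at least $2^{t-1}$.
\end{corollary}
\begin{proof}
A smaller proof would have a rejected line but no first one, by Lemmas \ref{lem:rules} and \ref{lem:axioms}.
\end{proof}

It remains to choose the parameters and to return to Conjecture \ref{conj} and Question \ref{quest}. Put $\delta=32^{-d}/3$.

\begin{theorem}\label{thm:php}
Let $k\ge1$, and let $M=\min(\sqrt n,n/k)$ be sufficiently large in terms of $d$. Every depth-$d$ Frege proof of $\PHP^{n+k}_n$ with counting axioms has size at least $2^{M^\delta}$.

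In particular, bounded-depth proofs of $\PHP^{n+1}_n$ from instances of $\UCP$ have size $2^{n^{\Omega(1)}}$, and Conjecture \ref{conj} holds.
\end{theorem}
\begin{proof}
Let $N=\lfloor M/5\rfloor$ and $m=N+k$. Then $2Nm+N\le2N^2+3kN\le n$, so Definition \ref{def:B1} applies. Let $t$ be the least multiple of $5$ with $t\ge M^\delta+1$. Then $L^{32^d}=O_d(M^{2/3})$, so \eqref{eq:param} holds for large $M$. Apply Corollary \ref{cor:main}.

By Example \ref{ex:ucp}, instances of $\UCP$ can be replaced by counting axioms, at a polynomial cost in size and a constant cost in depth.
\end{proof}

Let $T_2(R)$ be bounded arithmetic with a new binary relation symbol $R$ and induction for all bounded formulas.

\begin{corollary}
There is a model of $T_2(R)$ in which $\UCP$ holds for all relations defined by bounded formulas with parameters, and $R$ is an injection from $[n+1]$ into $[n]$ for some $n$. In this model no bounded formula defines a bijection between $[a]$ and $[b]$ with $a\neq b$.
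\end{corollary}
\begin{proof}
Otherwise $T_2(R)$ with the $\UCP$ scheme proves the pigeonhole principle for $R$. The Paris--Wilkie translation \cite[Section 9.1]{Krajicek} turns a $T_2(R)$-proof of a bounded formula from bounded axioms into constant-depth Frege proofs, of size $2^{(\log n)^{O(1)}}$, from the translations of those axioms. This contradicts Theorem \ref{thm:php}. Finally, a bijection between $[a]$ and $[b]$ with $a>b\ge1$ violates $\UCP^{1,a,b}$.
\end{proof}

\begin{theorem}
The tautologies $\TR_N$ have size $N^{O(1)}$ and contain no counting gates. For every $p\ge2$ they have constant-depth Frege proofs of size $N^{O(1)}$ with counting gates modulo $p$. For every $d$ and all sufficiently large $N$, their depth-$d$ Frege proofs with counting axioms have size at least $2^{N^\delta}$.

In particular, the answer to Question \ref{quest} is positive. The separation is exponential, even between the gates of one modulus and the axioms of all moduli together.
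\end{theorem}
\begin{proof}
The upper bound is Proposition \ref{prop:upper}. For the lower bound, apply Corollary \ref{cor:main} with $t$ the least multiple of $5$ such that $t\ge N^\delta+1$.
\end{proof}

\end{document}
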